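# Gradient Hölder continuity for parabolic double phase problems under the sharp gap condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that bounded weak solutions of the parabolic double phase equation have a Hölder continuous spatial gradient whenever $1<p\le q\le p+\alpha$. The coefficient is $\alpha$-Hölder continuous in space and only measurable in time. The same holds for systems if $q<p+\alpha$, and for continuous solutions of systems if $q=p+\alpha$. This is the parabolic counterpart of the theorem of Colombo and Mingione.

## 1. Introduction

Let $n\ge2$, $N\ge1$, let $\Omega\subset\mathbb R^n$ be open, and put $\Omega_T=\Omega\times(0,T)$. We study solutions $u:\Omega_T\to\mathbb R^N$ of

$$\partial_tu=\operatorname{div}\big(|Du|^{p-2}Du+a(x,t)|Du|^{q-2}Du\big),\qquad a\ge0. \tag{1.1}$$

### Previous results

In the elliptic case, bounded scalar minimizers have a Hölder continuous gradient if $a\in C^{0,\alpha}$ and $q\le p+\alpha$. This is due to Colombo and Mingione [9]; see [15] for general growth. The gap is sharp: for every $\varepsilon>0$ there are exponents $q<p+\alpha+\varepsilon$ and bounded minimizers that are not locally Lipschitz [13, 14]. These are stationary solutions of (1.1).

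The best results for (1.1) that I know are the following.

- **Higher integrability.** For $a\in C^{\alpha,\alpha/2}$ and $p\ge2$, Kim, Kinnunen and Moring [17] proved higher integrability of $Du$ when $q\le p+2\alpha/(n+2)$. Calderón–Zygmund estimates followed. For bounded solutions, higher integrability was extended to $q\le p+\alpha$ by Kim and Oh [16] and by Chlebicka, Garain and Kim [7].
- **Hölder continuity of $u$.** Kim, Moring and Särkiö [18] proved this for bounded scalar solutions with $a\in C^{\alpha,\alpha/2}$ and $2\le p<q\le p+\alpha$.
- **Lipschitz continuity.** Sen and Siltakoski [20] proved this for continuous scalar solutions when $q\le p+1$ and $a$ is Lipschitz in $x$, and continuous and almost increasing in $t$.
- **Hölder continuity of $Du$ when $a=a(t)$.** Oh [19] proved this without a gap condition for $p\ge2$, Hölder continuous $a(t)$ and $Du\in L^q$. See also [1], where the gradient is assumed bounded.

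The recent Schauder estimates [3, 2] allow coefficients that are Hölder in $x$ and measurable in $t$. They require one fixed growth law, which excludes a change of phase. To my knowledge, for Hölder coefficients that depend on $x$ and may vanish, even the boundedness of $Du$ was open.

### New results

A *weak solution* of (1.1) is a distributional solution $u\in L^\infty_{\rm loc}(0,T;L^2_{\rm loc})$ with $|Du|^p+a|Du|^q\in L^1_{\rm loc}$. We do not assume $Du\in L^q$.

**Theorem 1.** Let $0<\alpha\le1$ and $1<p\le q\le p+\alpha$. Let $a\ge0$ be bounded and measurable, with $|a(x,t)-a(y,t)|\le [a]\,|x-y|^\alpha$. Let $u$ be a locally bounded weak solution of (1.1). If both $N\ge2$ and $q=p+\alpha$, assume also that $u$ is continuous. Then
$$Du\in C^{\beta,\beta/2}_{\rm loc}(\Omega_T),\qquad \beta=\beta(n,N,p,q,\alpha)>0.$$
Local boundedness is automatic if $\max\{q,2\}<p(n+2)/n$.

In particular, in the range $2\le p\le q\le p+2\alpha/(n+2)$ of [17], *every* weak solution of the system (1.1) has a Hölder continuous gradient. I do not know whether the continuity assumption can be dropped for systems at the endpoint $q=p+\alpha$.

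We prove a more general statement. Write $z=(x,t)$ and consider

$$\partial_tu=\operatorname{div}\mathcal A(z,Du),\qquad \mathcal A(z,\xi)=h(z,|\xi|)\,\xi, \tag{1.2}$$

where $h>0$ is measurable in $z$ and $C^2$ in $s>0$. Put $\langle s\rangle=\max\{s,1/s\}$. For constants $1<p\le q$, $\Lambda\ge0$, $L\ge1$, $0<\alpha\le1$ and $0\le\gamma\le\alpha$, assume

$$p-2\le s\partial_s\log h\le q-2,\qquad |(s\partial_s)^2\log h|\le\Lambda, \tag{H1}$$

$$L^{-1}\le h(z,1)\le L,\qquad \Big|\log\frac{h(x,t,s)}{h(y,t,s)}\Big|\le L|x-y|^\alpha\langle s\rangle^\gamma. \tag{H2}$$

Let $G(z,\xi)=\int_0^{|\xi|}h(z,s)s\,ds$. Weak solutions are defined as above, with $G(\cdot,Du)\in L^1_{\rm loc}$.

**Theorem 2.** Assume (H1) and (H2), and let $u$ be a weak solution of (1.2).

1. Suppose that $u$ is locally bounded, and that (a) $\gamma<\alpha$, or (b) $N=1$, or (c) $u$ is continuous. Then $Du\in C^{\beta,\beta/2}_{\rm loc}$ with $\beta=\beta(n,N,p,q,\Lambda,\alpha)>0$. In cases (a) and (b), the local estimates depend on $u$ only through its local supremum norm.
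2. If $\max\{q,2\}<p(n+2)/n$, then $u$ is locally bounded.

Theorem 1 is the case $h=s^{p-2}+as^{q-2}$. Indeed, (H1) holds with $\Lambda=(q-p)^2$, and (H2) holds with $\gamma=q-p$ because
$$h(x,t,s)/h(y,t,s)\le1+[a]|x-y|^\alpha s^{q-p}.$$

Theorem 2 also covers $h=s^{p(x,t)-2}$, with $\gamma=\alpha/2$, for a bounded exponent with $\inf p>1$ that is Hölder in $x$ and measurable in $t$. The theorem of Bögelein and Duzaar [4] assumes Hölder continuity in $t$ as well.

### Method

The scheme comes from the appendix of El Hajj, Jeon and Shahgholian [12], on the $p$-parabolic equation with singular absorption. They compare the solution with homogeneous replacements and update the *shape* of the cylinders together with the growth estimate, until the gradient scale at radius $r$ is at most $r^{-\varepsilon}$. A Campanato step between radii $r$ and $r^{1+d}$ then absorbs this small loss. No gradient bound is needed beforehand. Section 5 follows this scheme.

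Three further ingredients make it work for (1.2).

- A change of time variable normalizes all phases at once, without continuity in $t$ (Section 2.4).
- A comparison estimate is proved without higher integrability (Section 4). It combines Minty's monotonicity argument with a commutator identity of the kind used by Constantin, E and Titi [10].
- At the scalar endpoint, the comparison principle reduces large oscillations to small ones (Section 5, Step 4).

Section 3 adapts the classical arguments of DiBenedetto–Friedman [11] and Choe [8].

## 2. Preliminaries

Increasing $q$ or decreasing $p$ weakens (H1) and does not affect (H2). So we assume $q\ge2$ throughout. We also assume $p\le2$, except in Sections 2.1, 2.3 and 6.2.

A constant is *structural* if it depends only on $n,N,p,q,\Lambda,\alpha$. We write $Q_\rho=B_\rho\times(-\rho^2,0]$, $q'=q/(q-1)$, and $\operatorname{avg}$ for mean values. Cutoff functions take values in $[0,1]$ and vanish near the parabolic boundary. We fix a standard radial mollifier $\phi$, positive in $B_1$, and write $f_\varepsilon=f*\phi_\varepsilon$ for convolution **in $x$ only**.

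### 2.1 Elementary inequalities

By (H1), the ratio $h(z,\lambda s)/h(z,\lambda)$ lies between $s^{p-2}$ and $s^{q-2}$. With $\iota=s\partial_s\log h$,

$$D_\xi\mathcal A=h\Big(I+\iota\,\frac{\xi\otimes\xi}{|\xi|^2}\Big),\qquad |D^2_\xi\mathcal A|\le \frac{Ch}{|\xi|}. \tag{2.1}$$

The eigenvalues of $D_\xi\mathcal A$ are comparable to $h$. Thus $G$ is convex, $\mathcal A=D_\xi G$ is monotone, and $pG\le\mathcal A\cdot\xi\le qG$.

The increasing function $g(s)=sh(z,s)$ satisfies $g(s)s'\le g(s)s+g(s')s'$. Rescaling $s'$ gives, for every $\theta>0$,

$$|\mathcal A(z,\xi)||\xi'|\le\min\big\{\theta G(z,\xi)+C_\theta G(z,\xi'),\ C_\theta G(z,\xi)+\theta G(z,\xi')\big\}. \tag{2.2}$$

If $L^{-1}\le h(z,1)\le L$, then, with constants depending also on $L$,

$$c|\xi|^p-C\le G\le C(1+|\xi|)^q,\qquad |\mathcal A|^{q'}\le C(1+G). \tag{2.3}$$

### 2.2 Regular solutions

Call $h$ *regular* if it satisfies (H1) and lies between two positive constants. These two constants never enter our final estimates. A *regular solution* on $B\times I$ is a solution in $C(\bar I;L^2)\cap L^2(I;W^{1,2})$ for a regular $h$.

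For regular $h$, the field $\mathcal A$ is Lipschitz and strongly monotone in $\xi$. The following facts are therefore standard.

- The Cauchy–Dirichlet problem has a regular solution for every datum $g\in C(\bar I;L^2)\cap L^2W^{1,2}$ with $\partial_tg\in L^2W^{-1,2}+L^1L^2$.
- If $|g|\le M$, then the solution $v$ satisfies $|v|\le M$, as one sees by testing with $(|v|-M)_+v/|v|$. If $N=1$, the comparison principle holds.
- Let $w$ be a regular solution and $S=\mathcal A(\cdot,Dw)$. For every $\Phi\in C^2(\mathbb R^N)$ with bounded Hessian, in distributions,

$$\partial_t\Phi(w)-\operatorname{div}\big(\nabla\Phi(w)\cdot S\big)+S\cdot D[\nabla\Phi(w)]=0. \tag{2.4}$$

### 2.3 Moser iteration

**Lemma 3.** Let $k\ge p$, $m_0\ge2$ and $m_0>m_*:=n(q-p)/k$. Let $0<\rho_0<R_0\le1$. Suppose that $U\ge1$ satisfies

$$\sup_{-\rho^2<t<0}\int_{B_\rho}U^m+\iint_{Q_\rho}\big|DU^{\frac{m+p-2}k}\big|^k\le\Big(\frac{C_0m}{R-\rho}\Big)^{C_0}\iint_{Q_R}U^{m+q-2} \tag{2.5}$$

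for all $m\ge m_0$ and $\rho_0\le\rho<R\le R_0$ for which the right side is finite. Then
$$\sup_{Q_{\rho_0}}U\le C\Big(1+\iint_{Q_{R_0}}U^{m_0+q-2}\Big)^C,$$
where $C$ depends only on $n,p,q,k,m_0,C_0,\rho_0,R_0$.

*Proof.* The Gagliardo–Nirenberg inequality gives
$$\iint_{Q_\rho} f^{k(1+\mu/n)}\le C\Big(\sup_t\int_{B_\rho} f^\mu\Big)^{k/n}\iint_{Q_\rho}(|Df|^k+f^k).$$
Take $f=U^{(m+p-2)/k}$ and $\mu=km/(m+p-2)$. This $\mu$ stays in a compact subset of $(1,\infty)$, so $C$ is independent of $m$.

Put $\chi=1+k/n$ and $m_{j+1}=\chi m_j-(q-p)$, so that $m_j-m_*=\chi^j(m_0-m_*)$. Put $R_j=\rho_0+2^{-j}(R_0-\rho_0)$ and $Y_j=1+\iint_{Q_{R_j}}U^{m_j+q-2}$. Then $Y_{j+1}\le C^{j+1}Y_j^\chi$, and hence $Y_j\le(CY_0)^{\chi^j}$. Take $(m_j+q-2)$-th roots and let $j\to\infty$. ∎

**Lemma 4.** Assume (H1) and $L^{-1}\le h(z,1)\le L$ in $Q_1$. Let $w$ be a weak solution satisfying (2.4). If $m_0\ge2$ and $m_0>n(q-p)/p$, then
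$$\sup_{Q_{1/2}}|w|\le C\Big(1+\iint_{Q_1}|w|^{m_0+q-2}\Big)^C,\qquad C=C(n,p,q,L,m_0).$$

*Proof.* Let $U=(1+|w|^2)^{1/2}$ and $\Phi(w)=\frac12\int_0^{|w|^2}\psi$. Here $\psi\ge0$ is $C^1$, nondecreasing and eventually constant. Then $S\cdot D[\nabla\Phi(w)]\ge\psi\,G(z,Dw)$.

Test (2.4) with $\zeta^q$, where $\zeta$ is a cutoff between $Q_\rho$ and $Q_R$. By (2.2) and (2.3),
$$q\zeta^{q-1}|D\zeta||w||S|\le\tfrac12\zeta^qG(z,Dw)+C(1+|D\zeta|)^qU^q.$$
Absorb the first term and let $\psi(|w|^2)$ increase to $U^{m-2}$. Then $\Phi(w)$ increases to $(U^m-1)/m$. By (2.3) we obtain (2.5) with $k=p$, and Lemma 3 applies. ∎

### 2.4 Intrinsic cylinders

Fix $z_0=(x_0,t_0)$ and define
$$Q(r,\lambda)=B_r(x_0)\times\Big\{t\le t_0:\ \int_t^{t_0}h(x_0,t',\lambda)\,dt'<r^2\Big\}.$$
By (H1), for $\Gamma\ge1\ge\eta>0$,

$$Q(r,\Gamma\lambda)\subset Q(\Gamma^{1/2}r,\lambda),\qquad Q(r,\eta\lambda)\subset Q(\eta^{-q/2}r,\lambda). \tag{2.6}$$

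Given a regular solution $u$ on $Q(r,\lambda)$ and $c\in\mathbb R^N$, set
$$\tau=-\frac1{r^2}\int_t^{t_0}h(x_0,t',\lambda)\,dt',\qquad w(y,\tau)=\frac{u(x_0+ry,t)-c}{\lambda r}.$$
This change of variables is bi-Lipschitz and maps $Q(\rho r,\lambda)$ onto $Q_\rho$. The function $w$ is a regular solution in $Q_1$ for
$$\tilde h(y,\tau,s)=h(x_0+ry,t,\lambda s)/h(x_0,t,\lambda),$$
which satisfies (H1) with the same constants.

Call a regular solution in $Q_1$ *$\delta$-normalized* if its coefficient satisfies
$$h(0,t,1)=1,\qquad \Big|\log\frac{h(x,t,s)}{h(0,t,s)}\Big|\le\delta\langle s\rangle.$$
If (H2) holds and $\lambda\ge1$, then $w$ is $\delta$-normalized with

$$\delta=Lr^\alpha\lambda^\gamma. \tag{2.7}$$

Call a solution *frozen* if it is $0$-normalized. Rescaling a frozen solution gives a frozen solution for every $\lambda>0$.

Finally, define the excess on the top time slice:
$$e(u;\rho)=\inf_{\ell\text{ affine}}\ \frac1\rho\Big(\operatorname*{avg}_{B_\rho(x_0)}|u(\cdot,t_0)-\ell|^2\Big)^{1/2}.$$
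It satisfies $e(u;\rho r)=\lambda\,e(w;\rho)$, and $e(u;\rho)\le(R/\rho)^{1+n/2}e(u;R)$ for $\rho\le R$. So it suffices to prove power decay of $e$ along a geometric sequence of radii.

## 3. The frozen system

**Proposition 5.** There are structural constants $C$ and $\beta_0\in(0,\frac12]$ such that every frozen solution $v$ in $Q_1$ with $|v|\le2$ satisfies
$$\operatorname*{osc}_{Q_\rho}v\le C\rho,\qquad e(v;\rho)\le C\rho^{\beta_0}\qquad(0<\rho\le1).$$

*Proof.* Write $A(t,\xi)=h(t,|\xi|)\xi$, $Z=|Dv|^2$ and $h=h(t,|Dv|)$.

**Step 1. The differentiated system.** Difference quotients give $D^2v\in L^2(Q_R)$ for $R<1$, and $\partial_tv_{x_j}=\operatorname{div}(D_\xi A\,Dv_{x_j})$.

Let $\psi\ge0$ be Lipschitz, nondecreasing and eventually constant, and let $\Psi(Z)=\int_0^Z\psi$. Multiply by $2\psi(Z)v_{x_j}$ and sum over $j$. By (2.1) we obtain, weakly,

$$\partial_t\Psi(Z)-\operatorname{div}\big(h\mathsf B\,D\Psi(Z)\big)+c\,h\big(\psi(Z)|D^2v|^2+\psi'(Z)|DZ|^2\big)\le0. \tag{3.1}$$

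Here $\mathsf B_{ij}=\delta_{ij}+\iota\,v_{x_i}\cdot v_{x_j}/Z$ satisfies $(p-1)I\le\mathsf B\le(q-1)I$. Terms containing $h$ are read as zero on $\{Dv=0\}$, where $D^2v=0$ a.e.

**Step 2. The gradient bound.** Put $U=\max\{|Dv|,1\}$ and $H=hZ$. Then $H\le U^q$, and $H\ge U^p\ge U$ where $Z\ge1$.

For $m\ge2$, test (3.1) with $\zeta^2$, use $|DZ|\le2|Dv||D^2v|$, and let $\psi(Z)$ increase to $U^{m-2}$. This gives

$$\sup_t\int\frac{U^m-1}m\zeta^2+\iint hU^{m-2}|D^2v|^2\zeta^2\le C\iint\big(HU^{m-2}|D\zeta|^2+U^m|\partial_t\zeta^2|\big). \tag{3.2}$$

Hence (2.5) holds with $k=2$ and structural constants. Since $h$ is regular, (2.5) also holds with $p=q=2$ and nonstructural constants. Lemma 3 therefore shows that $Dv$ is bounded on $Q_R$ for $R<1$. In particular $X=\iint HU^m\zeta^2$ is finite.

We now bound $X$, with constants that may depend on $m$. Since $HU^m\le C$ where $U\le2$, integration by parts gives
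$$
\begin{aligned}
X&\le C+2\iint\zeta^2(U^m-1)A(t,Dv)\cdot Dv\\
&=C-2\iint v\cdot\operatorname{div}\big(\zeta^2(U^m-1)A(t,Dv)\big)\\
&\le C+C\iint_{\{Z>1\}}\big(\zeta^2hU^m|D^2v|+\zeta|D\zeta|HU^{m-1}\big)\\
&\le C+\tfrac12X+C\iint\big(\zeta^2hU^{m-2}|D^2v|^2+|D\zeta|^2HU^{m-2}\big).
\end{aligned}
$$
Take $\zeta=\zeta_0^{m+q}$, where $\zeta_0$ is a cutoff equal to $1$ on $Q_{3/4}$. By (3.2) and the inequality $U^m\le1+HU^{m-1}$,
$$X\le C+C_1\iint\zeta_0^{2(m+q-1)}HU^{m-1}.$$
The set where $\zeta_0^2U\ge2C_1$ contributes at most $X/2$. On its complement the integrand is at most $(\zeta_0^2U)^{m+q-1}\le C$.

So $X\le C$, and $\iint_{Q_{3/4}}U^m\le C_m$ for every $m$. Lemma 3 now gives

$$|Dv|\le\lambda_0\quad\text{in }Q_{1/2},\qquad\lambda_0\ge1\text{ structural}. \tag{3.3}$$

For $\rho\le\frac12$, the equation gives $|\frac d{dt}\int v\phi_\rho\,dx|\le C/\rho$. Together with (3.3), this proves the oscillation bound.

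*In Steps 3 and 4, $v$ is any frozen solution with $|Dv|\le1$ in $Q_1$.* Put
$$\xi_\rho=\operatorname*{avg}_{Q_\rho}Dv,\qquad E(\rho)^2=\operatorname*{avg}_{Q_\rho}|Dv-\xi_\rho|^2.$$

**Step 3. Small excess.** We claim that there is a structural $\varepsilon_1>0$ such that

$$|\xi_{1/2}|\ge\tfrac34,\quad E(\tfrac12)\le\varepsilon_1\quad\Longrightarrow\quad e(v;\rho)\le C\rho^{1/2}\ \text{ for all }\rho\le1. \tag{3.4}$$

For $\frac14\le|\xi|\le2$ and $|\xi'|\le1$, the difference $\Delta A=A(t,\xi')-A(t,\xi)$ satisfies

$$
\begin{gathered}
\Delta A\cdot(\xi'-\xi)\ge c|\xi'-\xi|^2,\qquad|\Delta A|\le C|\xi'-\xi|,\\
|\Delta A-D_\xi A(t,\xi)(\xi'-\xi)|\le C|\xi'-\xi|^2.
\end{gathered}\tag{3.5}
$$

This follows from (2.1) if $|\xi'-\xi|\le\frac18$. Otherwise use that case, monotonicity along the segment, and boundedness of $A$.

Consequently, for affine $\ell(x)$ with $\frac14\le|D\ell|\le2$ and for $\rho\le\frac12$, testing with $(v-\ell)\zeta^2$ gives

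$$e(v;\rho)^2+E(\rho)^2\le C\rho^{-2}\operatorname*{avg}_{Q_{2\rho}}|v-\ell|^2. \tag{3.6}$$

If $|\xi_\rho|\ge\frac12$, then (3.5) also gives $|\frac d{dt}\int v\phi_\rho|\le C\rho^{-1}\operatorname{avg}_{B_\rho}|Dv-\xi_\rho|$. By Poincaré's inequality on time slices, there is then an affine $\ell_\rho$ with gradient $\xi_\rho$ such that

$$\operatorname*{avg}_{Q_\rho}|v-\ell_\rho|^2\le C\rho^2E(\rho)^2. \tag{3.7}$$

We next show that there are structural $\theta\in(0,\frac14)$ and $\varepsilon_0>0$ such that

$$|\xi_\rho|\ge\tfrac12,\quad E(\rho)\le\varepsilon_0\quad\Longrightarrow\quad E(\theta\rho)\le\theta^{1/2}E(\rho). \tag{3.8}$$

By scaling take $\rho=1$. Fix $\theta$, and suppose that (3.8) fails for solutions $v_j$, with fields $A_j$ and $E_j=E_j(1)\to0$. Let $\ell^j$ be given by (3.7) and put $w_j=(v_j-\ell^j)/E_j$. By (3.5),
$$\partial_tw_j=\operatorname{div}(\mathbb A_j(t)Dw_j+F_j),\qquad|F_j|\le C\min\{|Dw_j|,E_j|Dw_j|^2\},$$
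where $\mathbb A_j(t)=D_\xi A_j(t,D\ell^j)$ is uniformly bounded and elliptic.

The norms of $w_j$ in $L^2W^{1,2}$ and of $\partial_tw_j$ in $L^2W^{-1,2}$ have structural bounds. By the Aubin–Lions lemma, a subsequence converges in $L^2(Q_1)$ to some $w$. We may also assume $\mathbb A_j\to\mathbb A$ weakly-$*$. Moreover $F_j\to0$ in $L^1$.

Since $\mathbb A_j$ does not depend on $x$, both spatial derivatives can be moved onto the test function. So $\partial_tw=\operatorname{div}(\mathbb A(t)Dw)$. Energy estimates for the spatial derivatives of this linear system bound $D^2w$, and hence $\partial_tw$, on $Q_{1/2}$. Thus $|w-\ell|\le C\theta^2$ in $Q_{2\theta}$ for some affine $\ell$.

Apply (3.6) to $v_j$ and $\ell^j+E_j\ell$. This gives $\limsup E_j(\theta)/E_j\le C\theta$ with $C$ structural. That is a contradiction once $C\theta<\theta^{1/2}$, and (3.8) follows.

Finally, $|\xi_{\theta\rho}-\xi_\rho|\le CE(\rho)$. So for small $\varepsilon_1$ we can iterate (3.8) along the radii $\theta^i/2$, and the averages keep modulus at least $\frac12$. Now (3.6) and (3.7) give (3.4).

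**Step 4. An alternative.** There are structural $\sigma_0,\eta\in(0,1)$ such that

$$\text{either}\quad e(v;\rho)\le C\rho^{1/2}\ \text{ for all }\rho\le1,\qquad\text{or}\quad|Dv|\le\eta\ \text{ in }Q_{\sigma_0}. \tag{3.9}$$

For $0<\mu\le\frac14$, use (3.1) with $\psi(Z)=(Z-1+2\mu)_+\le2\mu$. Where $\psi>0$, $h$ is comparable to $1$. Test with $\zeta^2$ and absorb the cross term into the $\psi'$ term. This gives $\iint_{Q_{1/2}}\psi|D^2v|^2\le C\mu^2$, and therefore

$$\iint_{Q_{1/2}\cap\{Z>1-\mu\}}|D^2v|^2\le C\mu. \tag{3.10}$$

Let $\nu\in(0,\frac18)$. *Suppose first that* $|\{Z\le1-\nu\}|\le\nu|Q_1|$. Put $P=\min\{1,(8Z-6)_+\}Dv$. By (3.10) with $\mu=\nu$ and $\mu=\frac14$, and the Cauchy–Schwarz inequality,
$$\iint_{Q_{1/2}}\big(|DP|+|P-Dv|\big)\le C\nu^{1/2}.$$
Let $\xi(t)=\int Dv\,\phi_{1/2}\,dx$. Poincaré's inequality gives $\iint_{Q_{1/2}}|Dv-\xi(t)|\le C\nu^{1/2}$.

On the unit ball, $A(t,\cdot)$ is $(p-1)$-Hölder continuous with a structural constant. So the equation gives
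$$\Big|\frac{d\xi}{dt}\Big|\le C\int_{B_{1/2}}|A(t,Dv)-A(t,\xi(t))|\le C\int_{B_{1/2}}|Dv-\xi(t)|^{p-1}.$$
It follows that $E(\frac12)^2\le C\nu^{(p-1)/2}$. Also $|\xi_{1/2}|\ge1-C\nu-E(\frac12)$. Fix a structural $\nu$ so small that (3.4) applies. This gives the first alternative.

*Suppose instead that* $|\{Z\le1-\nu\}|>\nu|Q_1|$. In (3.1), let $\psi$ tend to the indicator function of $(\frac12,\infty)$. This shows that $f=\min\{\frac12,1-Z\}\ge0$ is a weak supersolution of a uniformly parabolic linear equation. Its matrix is $h\mathsf B$ on $\{Z>\frac12\}$ and $I$ elsewhere.

We have $\iint_{\mathcal K}f\ge\nu^2|Q_1|/2$ for a compact set $\mathcal K\subset B_1\times(-1,0)$ depending only on $n$ and $\nu$. Choose $\sigma_0$ with $\mathcal K\subset\{t<-2\sigma_0^2\}$. The weak Harnack inequality [21] gives $\iint_{\mathcal K}f\le C\inf_{Q_{\sigma_0}}f$. This gives the second alternative.

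**Step 5. Iteration.** Return to the original $v$. Put $\lambda_j=\eta^j\lambda_0$ and $r_j=\frac12\lambda_0^{-1/2}(\sigma_0\eta^{q/2})^j$. Choose $\beta_0\in(0,\frac12]$ so that $\lambda_j\le Cr_j^{\beta_0}$ for all $j$.

By (3.3) and (2.6), the bound $|Dv|\le\lambda_j$ holds on $Q(r_j,\lambda_j)$ for $j=0$. Whenever it holds, $e(v;\rho)\le\lambda_j$ for $\rho\le r_j$, and we may rescale and apply (3.9). The second alternative and (2.6) give the bound for $j+1$. The first gives $e(v;\rho)\le C\lambda_j(\rho/r_j)^{1/2}$ for all $\rho\le r_j$, and we stop. Whether or not the process stops, $e(v;\rho)\le C\rho^{\beta_0}$. ∎

## 4. The comparison estimate

A frozen solution need not have controlled energy for the original equation. This obstructs the usual comparison argument, which tests both equations with the difference of the solutions. We compare with a mollification instead.

**Proposition 6.** There are structural $C$ and $b\in(0,1)$ with the following property. Let $0<\delta\le1$, and let $w$ be a $\delta$-normalized solution with $|w|\le1$ in $Q_1$. Then there is a frozen solution $v$ in $Q_{1/2}$ with $|v|\le1$ and
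$$\sup_{-1/4\le t\le0}\|w(t)-v(t)\|_{L^2(B_{1/2})}\le C\delta^b.$$

*Proof.* We may assume that $\delta$ is small, since otherwise $v=0$ works. Let $S=\mathcal A(\cdot,Dw)$ and $A(t,\xi)=\mathcal A(0,t,\xi)$. Testing with $w\zeta^q$, and using (2.2) and (2.3), gives

$$\iint_{Q_{7/8}}\big(|Dw|^p+|S|^{q'}\big)\le C. \tag{4.1}$$

Define $k$, $\varepsilon$ and $K$ by
$$k=\frac{n+2q+1}{p-1},\qquad\varepsilon^{kq+1}=\delta^{(p-1)/2},\qquad K=\varepsilon^{-k}.$$
Then $K\le\delta^{-1/2}$. For small $\delta$ we also have $\varepsilon<\frac1{16}$ and $|Dw_\varepsilon|\le C/\varepsilon\le K/2$.

If $|\xi|\le\delta^{1/2}$, both $|\mathcal A|$ and $|A|$ are at most $C\delta^{(p-1)/2}$. If $\delta^{1/2}\le|\xi|\le K$, the normalization gives $|\mathcal A-A|\le C\delta^{1/2}K^{q-1}$. Hence

$$|\mathcal A(x,t,\xi)-A(t,\xi)|\le C_2\,\varepsilon/K\qquad\text{for }|\xi|\le K. \tag{4.2}$$

**Step 1. A commutator estimate.** On $Q_{3/4}$ define
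$$V=\tfrac12\big((|w|^2)_\varepsilon-|w_\varepsilon|^2\big),\qquad J=(w\cdot S)_\varepsilon-w_\varepsilon\cdot S_\varepsilon,$$
$$R=(S\cdot Dw)_\varepsilon-S_\varepsilon\cdot Dw_\varepsilon+C_2\,\varepsilon\,(1+|Dw|_\varepsilon).$$

For a constant matrix $\xi$ with $|\xi|\le K$, monotonicity of $\mathcal A$ and (4.2) give
$$(A(t,\xi)-S)\cdot(\xi-Dw)\ge-C_2\,\varepsilon(1+|Dw|).$$
Mollify this inequality. For a.e. $t$ and all $x\in B_{3/4}$ we get

$$(A(t,\xi)-S_\varepsilon)\cdot(\xi-Dw_\varepsilon)\ge-R\qquad\text{for all }|\xi|\le K. \tag{4.3}$$

The choice $\xi=Dw_\varepsilon(x,t)$ shows that $R\ge0$.

Now mollify (2.4) with $\Phi(w)=|w|^2/2$, and subtract the corresponding identity for the equation $\partial_tw_\varepsilon=\operatorname{div}S_\varepsilon$. The result is

$$\partial_tV+R=\operatorname{div}J+C_2\,\varepsilon(1+|Dw|_\varepsilon). \tag{4.4}$$

With $W(x,y,t)=w(x-y,t)-w_\varepsilon(x,t)$ we have
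$$V=\tfrac12\int\phi_\varepsilon(y)|W|^2\,dy,\qquad J=\int\phi_\varepsilon(y)\,W\cdot S(x-y,t)\,dy.$$
Here $|W|\le2$, and $\iint_{Q_{3/4}}\int\phi_\varepsilon|W|\,dy\le C\varepsilon$ by (4.1). By Hölder's inequality and (4.1), $\iint_{Q_{3/4}}(V+|J|)\le C\varepsilon^{1/q}$. Testing (4.4) with a cutoff therefore gives

$$\sup_{-1/4\le t\le 0}\int_{B_{5/8}}V+\iint_{Q_{1/2}}R\le C\varepsilon^{1/q}. \tag{4.5}$$

On each time slice we also have
$$V(x)=\tfrac14\iint\phi_\varepsilon(x-x')\phi_\varepsilon(x-x'')|w(x')-w(x'')|^2\,dx'dx''.$$
Integrate in $x$, and use $\phi*\phi\ge c\phi$ and Jensen's inequality. For every $t\in[-\frac14,0]$ this gives

$$\int_{B_{1/2}}|w-w_\varepsilon|^2\le C\int_{B_{5/8}}V\le C\varepsilon^{1/q}. \tag{4.6}$$

**Step 2. The replacement.** Let $v$ solve $\partial_tv=\operatorname{div}A(t,Dv)$ in $Q_{1/2}$ with datum $w_\varepsilon$. Then $|v|\le1$. The function $y(t)=\frac12\int_{B_{1/2}}|v-w_\varepsilon|^2$ vanishes at $t=-\frac14$, and
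$$y'(t)=-\int_{B_{1/2}}(A(t,Dv)-S_\varepsilon)\cdot(Dv-Dw_\varepsilon).$$
Put $f(t)=\int_{B_{7/8}}|S|\,dx$. We distinguish two kinds of times.

*Times with $f(t)\le\varepsilon^{-2q}$.* Here $|S_\varepsilon|\le C\varepsilon^{-n-2q}\le K^{p-1}/3$. If $|\xi|\ge K$, then $|Dw_\varepsilon|\le|\xi|/2$, and so
$$(A(t,\xi)-S_\varepsilon)\cdot(\xi-Dw_\varepsilon)\ge\tfrac12|\xi|\big(K^{p-1}-3|S_\varepsilon|\big)\ge0.$$
Thus (4.3) holds for *all* $\xi$, and $y'(t)\le\int_{B_{1/2}}R$.

*Times with $f(t)>\varepsilon^{-2q}$.* By convexity,
$$-A(t,Dv)\cdot(Dv-Dw_\varepsilon)\le G(0,t,Dw_\varepsilon)\le C\varepsilon^{-q}\le Cf(t).$$
Since $|v-w_\varepsilon|\le2$,
$$\int S_\varepsilon\cdot D(v-w_\varepsilon)=-\int\operatorname{div}S_\varepsilon\cdot(v-w_\varepsilon)\le C\varepsilon^{-1}f(t).$$
As $f^{1/(q-1)}\ge\varepsilon^{-2}$, we obtain $y'(t)\le C\varepsilon f(t)^{q'}$.

Integrating in time and using (4.1) and (4.5) gives $y\le C\varepsilon^{1/q}$. Together with (4.6), this proves the proposition, because $\varepsilon$ is a fixed power of $\delta$. ∎

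**Corollary 7.** Let $w$ be as in Proposition 6.

1. For $\theta\le\frac12$, $\ e(w;\theta)\le C(\theta^{\beta_0}+\theta^{-1-n/2}\delta^b)$.
2. There is a structural $C_*\ge2$ with the following property. For each $\rho\le\frac14$ there is $\delta(\rho)\in(0,1]$, independent of $w$, such that $\delta\le\delta(\rho)$ implies $\operatorname{osc}_{Q_\rho}w\le C_*\rho$.

*Proof.* Apply Proposition 5 to $2v(x/2,t/4)$. With Proposition 6, this gives part 1. It also gives a constant $c$ with $|v-c|\le C\rho$ in $Q_{2\rho}$.

Let $\hat w(x,t)=(w(2\rho x,4\rho^2t)-c)/(2\rho)$. Its coefficient satisfies $\frac13\le \hat h(z,1)\le 3$. Take $m_0=2+n(q-p)/p$ and $m=m_0+q-2$. Since $|w-v|\le2$,
$$\iint_{Q_1}|\hat w|^m\le C+C\rho^{-m-n}\delta^{2b}.$$
If $\delta^{2b}\le\rho^{m+n}$, Lemma 4 bounds $\hat w$ on $Q_{1/2}$ by a structural constant. ∎

## 5. The a priori estimate

**Proposition 8.** There are structural $\beta,\delta_*>0$ with the following property. Let $u$ be a regular solution in an open cylinder $Q$, assume (H2), and let $|u|\le M$ with $M>0$. Suppose that
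$$\text{(a) }\gamma<\alpha,\qquad\text{or (b) }N=1,\qquad\text{or (c) }LM^\alpha\le\delta_*.$$
Then on each $Q'\Subset Q$, the $C^{\beta,\beta/2}$ norms of $u$ and $Du$ are bounded in terms of the structural constants and $L,\gamma,M,Q,Q'$ only.

*Proof.* Put $\Gamma=C_*^2$ and $d=\alpha b/(n+4)$. Fix a structural $\sigma>0$ so small that
$$C_*\sigma\le\tfrac14,\qquad\Gamma\le\sigma^{-d\beta_0/2},$$
and set $\delta_*=\delta(C_*\sigma)$. This order of choices is possible because $C_*$ does not depend on $\rho$ in Corollary 7. Note that $\Gamma\le\sigma^{-1/2}$.

Fix $z_0\in Q'$. Call $(r,\lambda)$ *admissible* if
$$\lambda\ge1,\qquad Lr^\alpha\lambda^\gamma\le\delta_*,\qquad Q(r,\lambda)\subset Q,$$
and $|u-c|\le\lambda r$ on $Q(r,\lambda)$ for some $c\in\mathbb R^N$.

**Step 1. Almost Lipschitz growth.** Let $(r,\lambda)$ be admissible. Apply Corollary 7(2) with $\rho=C_*\sigma$ to the rescaled solution. By (2.6),
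$$\operatorname*{osc}_{Q(\sigma r,\Gamma\lambda)}u\le\operatorname*{osc}_{Q(C_*\sigma r,\lambda)}u\le C_*^2\sigma\lambda r=(\Gamma\lambda)(\sigma r).$$
Also $\sigma^\alpha\Gamma^\gamma\le\sigma^{\alpha/2}$. So if $(r_0,\lambda_0)$ is admissible, then so is $(r_j,\lambda_j)=(\sigma^jr_0,\Gamma^j\lambda_0)$ for every $j$, and
$$Lr_j^\alpha\lambda_j^\gamma\le\sigma^{\alpha j/2},\qquad\lambda_j\le\lambda_0\,\sigma^{-d\beta_0j/2}.$$

**Step 2. Absorbing the loss.** Apply Corollary 7(1) on $Q(r_j,\lambda_j)$ with $\theta=\frac12\sigma^{dj}$. Since $\alpha b/2-d(1+n/2)=d$,
$$e\big(u;\tfrac12\sigma^{(1+d)j}r_0\big)\le C\lambda_j\big(\sigma^{d\beta_0j}+\sigma^{dj}\big)\le C\lambda_0\,\sigma^{d\beta_0j/2}.$$
With $\beta_1=d\beta_0/(2+2d)$, it follows that

$$e(u;\rho)\le C\lambda_0(\rho/r_0)^{\beta_1}\qquad\text{for }\rho\le r_0/2. \tag{5.1}$$

**Step 3. Starting the iteration in cases (a) and (c).** For $r\le M$ we have $h(z,M/r)\ge r/(LM)$, so $Q(r,M/r)$ has height at most $LMr$. Moreover
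$$Lr^\alpha(M/r)^\gamma=LM^\gamma r^{\alpha-\gamma}\le LM^\alpha.$$
In either case, $(r,M/r)$ is admissible for a small $r$ depending only on the permitted quantities.

**Step 4. Starting the iteration in case (b).** Let $\rho=1/(2C_*)$, and define $\mu>0$ by $L\mu^\alpha=\min\{\delta_*,\delta(\rho)\}$. Let $r\le\mu$ be so small that $Q(r,\mu/r)\subset Q$, and put $\omega(r)=\operatorname{osc}_{Q(r,\mu/r)}u$. If $\omega(r)\le\mu$, then $(r,\mu/r)$ is admissible.

Suppose that $\omega=\omega(r)>\mu$. After adding a constant, $0\le u\le\omega$ on this cylinder. Let $\tilde u$ solve the *same* equation there with datum $g=\mu u/\omega$. We have $0\le g\le\mu$ and $0\le u-g\le\omega-\mu$. The equation is invariant under adding constants, so the comparison principle gives
$$0\le\tilde u\le\mu,\qquad 0\le u-\tilde u\le\omega-\mu.$$

Corollary 7(2) applies to the rescaling of $\tilde u$, because $Lr^\alpha(\mu/r)^\gamma\le L\mu^\alpha\le\delta(\rho)$. It shows that $\tilde u$ has oscillation at most $\mu/2$ on $Q(\rho r,\mu/r)$. By (2.6), this cylinder contains $Q(\rho^2r,\mu/(\rho^2r))$. Hence
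$$\omega(\rho^2r)\le\omega(r)-\mu/2.$$
Since $\omega\le2M$, we reach an admissible pair after at most $4M/\mu$ repetitions.

**Step 5. Conclusion.** In all cases, (5.1) holds uniformly for $z_0$ in compact subsets of $Q$. By Campanato's theorem [6], a bounded function satisfying $e\le C\rho^{\beta_1}$ at all centres is locally $C^{1,\beta_1}$, with corresponding bounds. So $u(\cdot,t)$ is locally bounded in $C^{1,\beta_1}$, locally uniformly in $t$.

The flux is then locally bounded, so $|\partial_tu_\varepsilon|\le C\varepsilon^{-1}$ and $|\partial_tDu_\varepsilon|\le C\varepsilon^{-2}$. Therefore
$$|u(x,t)-u(x,t')|\le C\varepsilon+C\varepsilon^{-1}|t-t'|,$$
$$|Du(x,t)-Du(x,t')|\le C\varepsilon^{\beta_1}+C\varepsilon^{-2}|t-t'|.$$
Take $\varepsilon=|t-t'|^{1/2}$ in the first estimate and $\varepsilon=|t-t'|^{1/3}$ in the second. The proposition follows with $\beta=2\beta_1/3$. ∎

## 6. Proof of Theorem 2

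Let $u$ be a weak solution and $S=\mathcal A(\cdot,Du)$. By (2.3), $S\in L^{q'}_{\rm loc}$. As in [5], we mollify in space only. The next lemma is a version of a standard estimate; compare [13].

**Lemma 9.** Let $f\ge0$, $\varepsilon\le1$ and $|\xi|\le\min\{C_0/\varepsilon,f_\varepsilon(z)\}$. Then
$$G(z,\xi)\le C\big(1+[G(\cdot,f)]_\varepsilon(z)\big),\qquad C=C(p,q,L,C_0).$$
The same holds for the kernel $\phi*\phi$.

*Proof.* We may assume $s=|\xi|\ge1$. Since $\gamma\le\alpha$ and $\varepsilon s\le C_0$, condition (H2) shows that $h(y,t,s)$ and $h(x,t,s)$ are comparable for $|x-y|\le2\varepsilon$. By (2.2),
$$h(z,s)s^2\le C\int\phi_\varepsilon(x-y)\,h(y,t,s)\,s\,f(y,t)\,dy\le\tfrac12h(z,s)s^2+C[G(\cdot,f)]_\varepsilon(z).\qquad∎$$

We also use the following consequence of (2.2) and Vitali's theorem.

**(V)** Let $\chi\ge0$ be bounded with compact support in $\Omega_T$. If $X_j\to X$ in measure and $\iint\chi\,G(\cdot,X_j)$ is bounded, then $\iint\chi\,S\cdot X_j\to\iint\chi\,S\cdot X$.

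Indeed, $|S||X_j|\le\theta G(\cdot,X_j)+C_\theta G(\cdot,Du)$ for every $\theta>0$, which gives uniform integrability.

### 6.1 Proof of part 1

For $0<\kappa<1$ set
$$h^\kappa(z,s)=h(z,\tau_\kappa(s)),\qquad\tau_\kappa(s)=\frac{s+\kappa}{1+\kappa s}.$$
The value $\tau_\kappa(s)$ lies in $[\kappa,1/\kappa]$, and between $s$ and $1$. Also $0\le s\partial_s\log\tau_\kappa\le1$ and $|(s\partial_s)^2\log\tau_\kappa|\le1$.

Since $p\le2\le q$, it follows that $h^\kappa$ is regular and satisfies (H1) and (H2), with $\Lambda+q$ in place of $\Lambda$. Its potential $G^\kappa(z,\cdot)$ converges to $G(z,\cdot)$ locally uniformly as $\kappa\to0$, and satisfies (2.3) uniformly in $\kappa$.

Choose $Q=B\times(t_1,t_2)\Subset\Omega_T$ around a given point, with $|u|\le M$ near $\bar Q$. In case (c), subtract a constant from $u$ and shrink $Q$ so that $LM^\alpha\le\delta_*$.

For small $\varepsilon$, the gradient $Du_\varepsilon$ is bounded on $Q$, and $\partial_tu_\varepsilon=\operatorname{div}S_\varepsilon\in L^1L^2$. Let $v=v^{\varepsilon,\kappa}$ be the regular solution for $h^\kappa$ in $Q$ with datum $u_\varepsilon$. Then $|v|\le M$, so Proposition 8 gives interior estimates independent of $\varepsilon$ and $\kappa$. It suffices to show that $u$ is a limit of these solutions.

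Extend $\varphi=v-u_\varepsilon$ by zero outside $B$. Test the difference of the two equations with $\chi\varphi$, where $\chi=t_2-t$. By convexity of $G^\kappa$,

$$\frac12\iint_Q|\varphi|^2+\iint_Q\chi\big[G^\kappa(z,Dv)-G^\kappa(z,Du_\varepsilon)\big]\le\iint\chi\,S\cdot D(\varphi_\varepsilon). \tag{6.1}$$

The last integral is over $\Omega\times(t_1,t_2)$.

*The limit $\kappa\to0$.* Along a subsequence, $v$ and $Dv$ converge locally uniformly in $Q$, to $v^\varepsilon$ and $Dv^\varepsilon$. The functions $D(\varphi_\varepsilon)=\varphi*D\phi_\varepsilon$ converge pointwise and boundedly. By Fatou's lemma, (6.1) holds with $G$ and $v^\varepsilon$ in place of $G^\kappa$ and $v$.

In particular, $I_\varepsilon=\iint_Q\chi\,G(z,Dv^\varepsilon)$ is finite. By (2.3) and weak compactness, $\varphi=v^\varepsilon-u_\varepsilon$ belongs to $W^{1,p}_0(B)$ for a.e. $t$.

*The limit $\varepsilon\to0$.* Lemma 9 with $f=|Du|$ and Vitali's theorem give $G(\cdot,Du_\varepsilon)\to G(\cdot,Du)$ in $L^1(Q)$. Since $|\varphi|\le2M$, Lemma 9 with $f=|D\varphi|$ gives
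$$\iint\chi\,G(z,D(\varphi_\varepsilon))\le C(1+I_\varepsilon).$$
By (6.1) and (2.2), $I_\varepsilon\le C+\frac12I_\varepsilon$. So $I_\varepsilon\le C$.

Along a subsequence, $v^\varepsilon\to\bar v$ and $Dv^\varepsilon\to D\bar v$ locally uniformly in $Q$. Then $D(\varphi_\varepsilon)\to(D\bar v-Du)\mathbf 1_Q$ in measure. By (V) and Fatou's lemma,
$$\frac12\iint_Q|\bar v-u|^2+\iint_Q\chi\big[G(z,D\bar v)-G(z,Du)-S\cdot(D\bar v-Du)\big]\le0.$$
The bracket is nonnegative by convexity. Hence $u=\bar v$, and $u$ satisfies the estimates of Proposition 8. ∎

### 6.2 Proof of part 2

Here $p$ is the original exponent, and $2\le q<p(n+2)/n$. The parabolic embedding gives $u\in L^{p(n+2)/n}_{\rm loc}\subset L^q_{\rm loc}$. By Lemma 4 with $m_0=2$ and parabolic scaling, it suffices to prove (2.4) for $u$.

First let $\Phi\in C_c^2(\mathbb R^N)$ and $\zeta\in C_c^\infty(\Omega_T)$. The function $u_\varepsilon$ is absolutely continuous in time, so
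$$\iint\Phi(u_\varepsilon)\,\partial_t\zeta=\iint S\cdot X_\varepsilon,\qquad X_\varepsilon:=D\big[(\zeta\nabla\Phi(u_\varepsilon))_\varepsilon\big].$$
We have $|X_\varepsilon|\le C/\varepsilon$ and $|X_\varepsilon|\le C(1+|Du|)*\phi_\varepsilon*\phi_\varepsilon$. Also $X_\varepsilon\to D[\zeta\nabla\Phi(u)]$ in measure. By Lemma 9 and (V) we can pass to the limit, which gives (2.4).

For a general $\Phi$ with bounded Hessian, apply this to $\Phi\,\vartheta(\cdot/R)$, where $\vartheta\in C_c^\infty(\mathbb R^N)$ equals $1$ near $0$. For $R\ge1$ these functions have uniformly bounded Hessians. Let $R\to\infty$. Dominated convergence applies because $|u|^2$, $|S||u|$ and $|S||Du|$ are locally integrable. ∎
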